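\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Bu}{B^{\uparrow}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\step}[1]{\medskip\noindent\underline{\textit{#1}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{The nodal line of the second eigenfunction of the $p$-Laplacian\\ in the disc is a diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $1<p<\infty$, each second Dirichlet eigenfunction of the $p$-Laplacian in the disc is odd with respect to a diameter. We prove the same for the minimizers of the pure Neumann eigenvalue $\lambda_{p,q}$ whenever $1\le q\le p$. This covers the first nontrivial Neumann eigenfunctions, the sublinear Lane--Emden equation, and the sign nonlinearity. In each case the solution is unique up to rotations and normalization. Both results come from a rigidity theorem: a foliated Schwarz symmetric solution is either radial or odd.

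\medskip
\noindent\textbf{Mathematics Subject Classification:} (primary) 35P30, 35B06, 35J92; (secondary) 35B05, 35J20, 49Q10.
\end{abstract}

\section{Introduction}

Let $B\subset\R^2$ be the unit disc and consider the nonlinear eigenvalue problem
\begin{equation}\label{eq}
-\Delta_pu=\lambda f_q(u)\quad\text{in }B,\qquad
f_q(t):=\begin{cases}|t|^{q-2}t,&q>1,\\ \sign(t),&q=1,\end{cases}
\end{equation}
where $\lambda>0$, $1<p<\infty$, and $1\le q\le p$, with one of the boundary conditions
\[
\text{(N)}\quad\partial_\nu u=0\ \text{ on }\partial B,\qquad\qquad
\text{(D)}\quad u=0\ \text{ on }\partial B.
\]
If $p=q=2$, separation of variables shows that the lowest sign-changing eigenfunctions have the form $J_1(\sqrt\lambda\,r)\cos(\theta-\theta_0)$, so that their nodal line is a diameter. For other exponents the variables do not separate, and it is an old question whether the conclusion survives. We show that it does. Below, $B_+:=B\cap\{x>0\}$.

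We start with the Neumann problem. McCurdy, Salda\~na, and Schiera \cite{MSS} study the nonlinear eigenvalue
\begin{equation}\label{lpq}
\lambda_{p,q}:=\inf\Big\{\int_B|\nabla u|^p:\ u\in W^{1,p}(B),\ \|u\|_q=\min_{c\in\R}\|u-c\|_q=1\Big\}.
\end{equation}
The constraint includes $\int_Bf_q(u)=0$ if $q>1$, and says that $0$ is a median of $u$ if $q=1$. They connect $\lambda_{p,q}$ with the Neumann--Cheeger problem and deduce that minimizers in a ball are not radial when $(p,q)$ is close to $(1,1)$. For $p=2$ and $1\le q<2$, Parini and Weth \cite{PW} proved that minimizers are axially symmetric and not radial. Our first theorem identifies the minimizers in the disc for all $q\le p$.

\begin{theo}\label{thmN}
Let $1<p<\infty$ and $1\le q\le p$. Then $\lambda_{p,q}$ has a minimizer $U$ which is odd in $x$, even in $y$, positive in $B_+$, and nondecreasing in $x$. Every minimizer is a rotation of $U$. In particular, the nodal set of every minimizer is a diameter, and
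\[
\lambda_{p,q}=2^{1-\frac pq}\min\Big\{\int_{B_+}|\nabla w|^p:\ w\in W^{1,p}(B_+),\ w=0\text{ on }\{x=0\},\ \|w\|_{L^q(B_+)}=1\Big\}.
\]
\end{theo}

Next we consider the Dirichlet problem with $q=p$. Let $\lambda_k(p;\Omega)$ be the Ljusternik--Schnirelman eigenvalues of a domain $\Omega$, defined with the Krasnoselskii genus. By \cite{AT}, $\lambda_2(p;\Omega)$ is the smallest eigenvalue above the first one. The odd extension of the first eigenfunction of $B_+$ is an eigenfunction in $B$, so $\lambda_2(p;B)\le\lambda_1(p;B_+)$. Equality has been conjectured, see \cite{ADS,ABP}, and is supported by the computations in \cite{Ho}.

Second eigenfunctions were shown to be nonradial by Parini \cite{Pa} for $p$ close to $1$, by Benedikt, Dr\'abek, and Girg \cite{BDG} in the disc with computer assistance, and by Anoop, Dr\'abek, and Sasi \cite{ADS} in all dimensions. Bobkov and Kolonitskii \cite{BK} proved that the nodal set reaches the boundary. To our knowledge, the equality was not known for any finite $p\ne2$.

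\begin{theo}\label{thmD}
For every $1<p<\infty$,
\[
\lambda_2(p;B)=\lambda_1(p;B_+).
\]
Up to a rotation and a constant factor, every second Dirichlet eigenfunction in $B$ is the odd extension of the first eigenfunction of $B_+$.
\end{theo}

As a consequence we obtain the multiplicity of the second eigenvalue and the second Cheeger constant of the disc. Let $h_1(\Omega)$ be the infimum of $P(E)/|E|$ over $E\subset\Omega$, and let $h_2(\Omega)$ be the infimum of $\max_iP(E_i)/|E_i|$ over disjoint $E_1,E_2\subset\Omega$. Here $P$ is the perimeter in $\R^2$ and all sets have positive measure.

\begin{coro}\label{cor}
For every $1<p<\infty$ one has $\lambda_2(p;B)=\lambda_3(p;B)<\lambda_4(p;B)$. Moreover, $h_2(B)=h_1(B_+)$.
\end{coro}

Theorems \ref{thmN} and \ref{thmD} rest on a statement in which minimality plays no role. We call $u$ \emph{foliated Schwarz symmetric} if, in polar coordinates, $\theta\mapsto u(r,\theta)$ is even and is nonincreasing on $[0,\pi]$ for each $r$. Rearrangement produces minimizers with this property, but says nothing about their oddness.

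\begin{theo}\label{thmS}
Let $u$ be a foliated Schwarz symmetric solution of \eqref{eq}, either with {\rm(N)} and $1\le q\le p$, or with {\rm(D)} and $1<q\le p$. Then $u$ is radial, or $u(-x,y)=-u(x,y)$ in $B$.
\end{theo}

To prove this we study the nodal domains of
\[
z(x,y):=u(x,y)+u(-x,y),
\]
which is the difference of two solutions. A Picone inequality shows that each of them meets the $y$-axis. A calibration built from the rotations of $u$ shows that each of them meets the $x$-axis. Hence they are centrally symmetric, and in the plane at most one of them can reach $\partial B$. Translation invariance then rules this out unless $u$ is radial or $z\equiv0$. Neither unique continuation nor a strong comparison principle is available at the critical points of $u$, and the proof has to avoid both.

Several ingredients are adapted from earlier work. The combination of planar nodal geometry with a Rellich identity was used by Lin \cite{Lin} for the Laplacian. Calibrating a monotone solution by its translates is the method of extremal fields, as in \cite{AAC}. The quotient of two solutions of the linearized equation is treated as in \cite{BCN}, and the radial pieces of Section \ref{sec:crit} are in the spirit of Brock's local symmetry \cite{Br}. Our use of polarization follows \cite{BWW,Ma}.

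The proof is two-dimensional, and we leave open both balls in dimension $N\ge3$ and the range $q>p$. For recent symmetry results on the superlinear Lane--Emden equation in the disc, see \cite{CLZ}.

\medskip

Section \ref{sec:pre} collects the tools. Section \ref{sec:crit} describes the critical set of a foliated Schwarz symmetric solution. In Section \ref{sec:nodal} we study the nodal domains of $z$ and prove Theorem \ref{thmS}. The remaining results are derived in Section \ref{sec:min}.

\subsection{Notation}

We write $f:=\lambda f_q$ with $\sign(0)=0$, $F(t):=\lambda|t|^q/q$, $p':=p/(p-1)$, and
\[
\cL(w):=\tfrac1p|\nabla w|^p-F(w).
\]
Solutions are weak solutions, in $W^{1,p}(B)$ for (N) and in $W^{1,p}_0(B)$ for (D). Throughout, $1\le q\le p$. We set $\Bu:=B\cap\{y>0\}$, $w^\pm:=\max\{\pm w,0\}$ and, for a solution $u$,
\[
\xi:=-u_\theta=yu_x-xu_y,\qquad \cR:=\{P\in\overline B:\ \nabla u(P)\ne0\}.
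\]
Points of $\overline B\setminus\cR$ are called critical. A \emph{centered annulus} is a set $\{r_1<r<r_2\}$ or $\{r_1<r\le1\}$ with $r_1\ge0$.

\section{Preliminaries}\label{sec:pre}

\subsection{Known facts}

\begin{itemize}
\item[(F1)] Solutions are bounded, by Moser iteration, and belong to $C^{1,\alpha}(\overline B)$ \cite{Lie}.
\item[(F2)] Let $w\in C^1(\overline O)$ satisfy $w\ge0$ and $0\le-\Delta_pw\in L^\infty$ in a connected open set $O$. Then $w\equiv0$ or $w>0$ in $O$. In the second case, if $O$ is a disc and $w(P)=0$ for some $P\in\partial O$, then $\nabla w(P)$ is nonzero and normal to $\partial O$ \cite{Va}.
\item[(F3)] If $-\Delta_pw=g\in L^\infty$, then $g=0$ a.e. in $\{\nabla w=0\}$ \cite{Lou}.
\item[(F4)] Let $h\in W^{1,2}$ solve $-\dv(\hat A\nabla h)=Vh$ in a planar disc, with $\hat A$ bounded and uniformly elliptic and $V\in L^s$, $s>1$. If $h$ vanishes in a nonempty open set, then $h\equiv0$ \cite{Al}.
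\end{itemize}

Let $u$ be a solution. In $\cR\cap B$ the equation is locally uniformly elliptic and $u\in W^{2,2}_{\rm loc}$. There $\nabla(f(u))=\nabla u\,\fm$ for a nonnegative Radon measure $\fm$, namely $\fm=f'(u)\,dx\,dy$ if $q>1$, and $\fm=2\lambda|\nabla u|^{-1}\mathcal H^1|_{\{u=0\}}$ if $q=1$. Differentiating \eqref{eq}, we see that every linear combination $w$ of $u_x,u_y,u_\theta$ satisfies
\begin{equation}\label{lin}
\int A\nabla w\cdot\nabla\varphi=\int w\varphi\,d\fm,\qquad
A:=|\nabla u|^{p-2}\Big(I+(p-2)\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}\Big),
\end{equation}
for all continuous $\varphi\in W^{1,2}$ with compact support in $\cR\cap B$.

We also need the conservation laws associated with rigid motions. If $K$ is a constant vector field or $K=(-y,x)$, then
\begin{equation}\label{noether}
\dv\big(\cL(u)K-(K\cdot\nabla u)|\nabla u|^{p-2}\nabla u\big)=0\quad\text{in the sense of distributions in }B.
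\end{equation}
Indeed, $u$ minimizes the convex functional $w\mapsto\int_B(\frac1p|\nabla w|^p-f(u)w)$ with its own boundary values. Differentiating along $u\circ(\mathrm{id}+t\psi K)$ with $\psi\in C^1_c(B)$, and using $f(u)\nabla u=\nabla F(u)$, gives \eqref{noether}.

\subsection{Three uniqueness lemmas}

The first lemma is a form of the D\'iaz--Sa\'a inequality \cite{DS}. It is the only place where $q\le p$ is essential.

\begin{lemma}\label{picone}
Let $u,v$ solve \eqref{eq} with the same boundary condition, and let $G$ be connected and relatively open in $\overline B$. Assume that $u,v>0$ in $G\cap B$ and that $u=v$ on the boundary of $G$ relative to $\overline B$. Then $u/v$ is constant in $G\cap B$.
\end{lemma}
\begin{proof}
For positive functions $a,b$ let $L(a,b):=|\nabla a|^p-|\nabla b|^{p-2}\nabla b\cdot\nabla(a^p/b^{p-1})$. By Picone's identity \cite{AH}, $L(a,b)\ge0$, with equality only where $\nabla(a/b)=0$. Put $u_\eps:=u+\eps$ and $v_\eps:=v+\eps$. We test the two equations with $(u_\eps^p-v_\eps^p)u_\eps^{1-p}$ and $(u_\eps^p-v_\eps^p)v_\eps^{1-p}$, extended by zero outside $G$, and subtract:
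\[
\int_G\big(L(u_\eps,v_\eps)+L(v_\eps,u_\eps)\big)=\int_G\Big(\frac{f(u)}{u_\eps^{p-1}}-\frac{f(v)}{v_\eps^{p-1}}\Big)(u_\eps^p-v_\eps^p).
\]
The last integrand is at most $f(u)u_\eps+f(v)v_\eps$. As $\eps\to0$, it tends to $\lambda(u^{q-p}-v^{q-p})(u^p-v^p)\le0$. Fatou's lemma, applied to both sides, gives $L(u,v)=0$ in $G\cap B$.
\end{proof}

\begin{lemma}\label{ode}
If a solution is radial in $\{r<r_0\}$ and $u(r_0)=u'(r_0)=0$, then $u\equiv0$ in $\{r<r_0\}$.
\end{lemma}
\begin{proof}
The function $E:=|u'|^p/p'+F(u)\ge0$ satisfies $E'=-|u'|^p/r\ge-p'E/r$. Thus $r^{p'}E$ is nondecreasing, and it vanishes at $r_0$.
\end{proof}

\begin{lemma}\label{cauchy}
Let $q>1$, and let $u,w$ solve \eqref{eq}, {\rm(D)} with $u_r=w_r$ on $\partial B$. Then $u=w$ in each component $\mathcal C$ of $\cR$ that meets $\partial B$.
\end{lemma}
\begin{proof}
Extend $h:=u-w$ by zero to a $C^1$ function on $\R^2$. Let $E$ be the set of points of $\mathcal C$ near which $h$ vanishes identically. Take $P\in\mathcal C$ in $\partial B$ or in $\overline E$. Then $\nabla w(P)=\nabla u(P)\ne0$. Hence, in a small disc around $P$, $h$ solves $-\dv(\hat A\nabla h)=Vh$ with $\hat A$ bounded and uniformly elliptic.

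The potential $V$ is bounded if $q\ge2$. If $q<2$, then $|V|\le C|u|^{q-2}$ in $B$ and $V=0$ outside, so $V\in L^s$ for $1<s<1/(2-q)$, because $\nabla u\ne0$. By (F4), $P\in E$. So $E$ is nonempty, open, and closed in $\mathcal C$.
\end{proof}

\section{The critical set of a foliated Schwarz symmetric solution}\label{sec:crit}

In this section and the next one, $u$ is a foliated Schwarz symmetric solution of \eqref{eq} with (N) or (D). Thus $\xi\ge0$ in $\Bu$, and $\xi=u_y=0$ on the $x$-axis. The function
\[
v(x,y):=-u(-x,y)
\]
is another foliated Schwarz symmetric solution of the same problem.

\begin{lemma}\label{dich}
If $\xi(P)=0$ at a point $P\in\cR\cap\Bu$, then the component of $\cR$ containing $P$ is a centered annulus in which $u$ is radial.
\end{lemma}
\begin{proof}
By \eqref{lin}, $\xi$ is a nonnegative supersolution of $\dv(A\nabla\xi)=0$ in $\cR\cap\Bu$. By the strong maximum principle, $\xi\equiv0$ in the component $\mathcal C$ of $\cR\cap\Bu$ containing $P$. Then $|\nabla u|$ is constant along each arc $\{r=\text{const}\}$ in $\mathcal C$, so such an arc cannot end at a critical point. Hence $\mathcal C=\{r_1<r<r_2,\ y>0\}$ and $u=\phi(r)$ in $\mathcal C$. Moreover $\phi'(r_1)=0$, and $\phi'(r_2)=0$ unless $r_2=1$. Since $u$ is even in $y$, the claim follows.
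\end{proof}

The next lemma is a maximum principle for the quotient $u_y/\xi$ which tolerates critical points.

\begin{lemma}\label{ratio}
Let $\zeta:=\pm u_y-\kappa\xi$ with $\kappa\ge0$. Let $G$ be a component of $\{\zeta>0\}\cap\Bu$ such that $\zeta=0$ on $\partial G$. Then $\xi\equiv0$ in $G$.
\end{lemma}
\begin{proof}
Note that $G\subset\cR$. If the claim fails, then $\xi>0$ in $G$ by the strong maximum principle.

\step{Step 1.} We show that $\zeta/\xi$ is constant in $G$. For $\delta>0$ let $\psi_\delta:=(\zeta-\delta)/\xi$ and $h_\delta:=\arctan(\psi_\delta^+)$. The support of $h_\delta$ is compact in $G$. We use \eqref{lin} with $(w,\varphi)=(\zeta,\xi h_\delta)$ and with $(w,\varphi)=(\xi,(\zeta-\delta)h_\delta)$. Subtracting,
\[
\int_{G\cap\{\zeta>\delta\}}\xi^2\,\frac{A\nabla\psi_\delta\cdot\nabla\psi_\delta}{1+\psi_\delta^2}
=\delta\int_G\xi h_\delta\,d\fm\le\frac{\pi\delta}2\int_G\xi\,d\fm.
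\]
The last integral is finite, because $\xi\,\fm=-\partial_\theta(f(u))$ and $f(u)$ is bounded and monotone in $\theta\in[0,\pi]$. Letting $\delta\to0$ and using Fatou's lemma, we obtain $\zeta=c\,\xi$ in $G$ for some $c>0$.

\step{Step 2.} We describe $G$. By Step 1, $(x-a)u_y-yu_x=0$ in $G$, where $a:=\mp1/(c+\kappa)\ne0$. So $u$ is locally a function $\phi$ of the distance $\varrho$ from $(a,0)$, and
\[
\zeta=c\,\xi=-c\,a\,y\,\phi'(\varrho)/\varrho.
\]
Along an arc $\{\varrho=\text{const}\}$ in $G$, $\zeta$ is therefore a positive multiple of $y$. As $\zeta=0$ on $\partial G$, such an arc can only end on the $x$-axis. Hence $G=\{\varrho_1<\varrho<\varrho_2,\ y>0\}$ and $u=\phi(\varrho)$ in $G$, where $\phi'(\varrho_2)=0$, and $\phi'(\varrho_1)=0$ unless $\varrho_1=0$. Integrating $(\varrho|\phi'|^{p-2}\phi')'=-\varrho f(\phi)$, we find $\int_{\varrho_1}^{\varrho_2}\varrho f(\phi)\,d\varrho=0$. Since $\phi$ is strictly monotone, it changes sign.

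\step{Step 3.} We reach a contradiction. Suppose $a>0$; otherwise argue with $v$ in place of $u$. Then $\phi'<0$, so $c_0:=\phi(\varrho_2)<0$. The point $P:=(a,\varrho_2)$ is critical. It lies in $\Bu$, because the circle $\{\varrho=\varrho_2\}\subset\overline B$ can touch $\partial B$ only on the $x$-axis.

We have $\varrho^2=r^2+a^2-2ar\cos\theta$, so $\partial_\theta\varrho>0$ at $P$. Every point near $P$ with $\varrho>\varrho_2$ is thus reached from $\{\varrho=\varrho_2\}$ by increasing $\theta$, and so $u\le c_0$ there. In a small disc tangent to $\{\varrho=\varrho_2\}$ at $P$ from outside, $c_0-u\ge0$ and $-\Delta_p(c_0-u)=-f(u)>0$. By (F2), $\nabla u(P)\ne0$, which is absurd.
\end{proof}

We now draw one consequence for each boundary condition.

\begin{prop}\label{inner}
A component $\mathcal C$ of $\cR$ that does not meet $\partial B$ is a centered annulus in which $u$ is radial.
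\end{prop}
\begin{proof}
All points of $\partial\mathcal C$ are critical. If $u_y\equiv0$ in $\mathcal C$, then $\nabla u$ is constant along vertical segments in $\mathcal C$, which is impossible. So, after reflecting $\mathcal C$ in the $x$-axis if necessary, a component $G$ of $\{\pm u_y>0\}\cap\Bu$ lies in $\mathcal C$. We have $u_y=0$ on $\partial G$, since $u_y=0$ on the $x$-axis and on $\partial\mathcal C$. Now apply Lemma \ref{ratio} with $\kappa=0$, and then Lemma \ref{dich}.
\end{proof}

\begin{prop}\label{cone}
Assume that $u$ satisfies {\rm(N)} and is not radial. Then $u_x\ge0$ in $\Bu$, and every zero of $u_x$ in $\Bu$ is a critical point.
\end{prop}
\begin{proof}
Let $\mathcal I$ be the set of $r\in(0,1)$ for which $u(r,\cdot)$ is constant. It is a proper, relatively closed subset of $(0,1)$. On $\partial B$ we have $u_y=u_\theta\cos\theta$, so $|u_y|\le\xi$ on $\partial\Bu$. By Lemma \ref{ratio} with $\kappa=1$ and Lemma \ref{dich},
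\begin{equation}\label{coneineq}
|u_y|\le\xi\quad\text{at all points of $\Bu$ with }r\notin\mathcal I.
\end{equation}

We claim that $\mathcal I=\emptyset$. Otherwise, a component $J$ of $(0,1)\setminus\mathcal I$ has an endpoint $r_0\in\mathcal I$. Let $c:=u(r_0,\cdot)$, and consider the fields $K_\pm:=(-y,x\mp1)$. By \eqref{coneineq}, $K_\pm\cdot\nabla u=-\xi\mp u_y\le0$ in $\Bu\cap\{r\in J\}$. Also, $K_\pm\cdot\nabla r=\mp y/r$.

From a point $P$ close to $(0,r_0)$ with $|P|\in J$, we can therefore reach $\{r=r_0\}$ by following one of these fields forwards, and also by following the other one backwards. This gives $u(P)\ge c$ and $u(P)\le c$. Hence $u\equiv c$ in a set $\{r\in J',\ |\theta-\frac\pi2|<\eps\}$, where $J'\subset J$ is an open interval, and the equation forces $c=0$. By monotonicity, $u\ge0$ in $\{r\in J',\ 0<\theta<\frac\pi2+\eps\}$, so $u\equiv0$ there by (F2). The same holds for $\frac\pi2-\eps<\theta<\pi$. Thus $J'\subset\mathcal I$, a contradiction.

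So \eqref{coneineq} holds in all of $\Bu$, and the proposition follows from
\[
yu_x=\xi+xu_y\ge(1-|x|)\,\xi\ge(1-|x|)\,|u_y|.\qedhere
\]
\end{proof}

\section{Nodal domains of the even part}\label{sec:nodal}

Let $z:=u-v$, which is even in $x$ and in $y$. By a \emph{nodal domain} we mean a component of $\{z\ne0\}\subset\overline B$. Exchanging $u$ and $v$ changes the sign of $z$, so in the proofs we may assume that $z>0$ in the nodal domain under consideration. Foliated Schwarz symmetry gives
\begin{equation}\label{sum}
u+v=u(x,y)-u(-x,y)\ge0\quad\text{in }\{x\ge0\}.
\end{equation}

\subsection{Nodal domains meet both axes}

\begin{lemma}\label{yaxis}
Every nodal domain meets the $y$-axis.
\end{lemma}
\begin{proof}
Suppose that $\Gamma\subset\{x>0\}$ is a nodal domain with $z>0$ in $\Gamma$. By \eqref{sum}, $u>0$ in $\Gamma$. We claim that $v\ge0$ in $\Gamma$. If $v(Q)<0$ at some $Q\in\Gamma$, then $v<0$ on the arc of $\{r=|Q|\}\cap\{x\ge0\}$ that leads from $Q$ to the $y$-axis in the direction of increasing $|\theta|$. On this arc $z=(u+v)-2v>0$. So the arc lies in $\Gamma$, which is impossible.

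By (F2), either $v\equiv0$ or $v>0$ in $\Gamma\cap B$. In view of Lemma \ref{picone}, in both cases $v=ku$ in $\Gamma$ for some $k\in[0,1)$. Since $u=v$ on $\partial\Gamma\cap B$, both functions vanish there. Choose a disc in $\Gamma$ whose boundary contains a point $P\in\partial\Gamma\cap B$. By (F2), $\nabla u(P)\ne0$, and $\nabla v(P)=k\nabla u(P)$.

If $P\in\{x>0\}$, then $u+v$ has a local minimum at $P$ by \eqref{sum}, although $\nabla(u+v)(P)\ne0$. If $P\in\{x=0\}$, then the disc is tangent to the $y$-axis, so $u_x(P)\ne0$. But $v_x=u_x$ on the $y$-axis, which contradicts $k<1$.
\end{proof}

The next proposition is the main step.

\begin{prop}\label{calib}
{\rm(a)} Every nodal domain meets the $x$-axis.

{\rm(b)} If $u$ satisfies {\rm(N)} and is not radial, then every nodal domain meets $\partial B$.
\end{prop}
\begin{proof}
Let $\Gamma$ be a nodal domain for which (a) or (b) fails, with $z>0$ in $\Gamma$. We may assume that $G:=\Gamma\cap\Bu$ is nonempty. We treat both cases together, using in $\Bu$ the coordinates
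\[
(\tau,\vt):=(r,\theta),\ \ \rho:=\tau\quad\text{in case (a)},\qquad\quad
(\tau,\vt):=(y,-x),\ \ \rho:=1\quad\text{in case (b)}.
\]
The area element is $\rho\,d\tau\,d\vt$, and $Dw:=(w_\tau,w_\vt/\rho)$ is the gradient in an orthonormal frame. For $0<\tau<1$, let $\ell_\tau$ be the corresponding closed half circle or chord. The values of $\tau$ in $G$ form an open interval $I$. We have the following properties.
\begin{itemize}
\item[(i)] $G$ is symmetric in $x$, and $u=v$ at all points of $\partial G$ with $0<\tau<1$.
\item[(ii)] For $\tau\in I$, $u$ is nonincreasing along $\ell_\tau$, and the zeros of $u_\vt$ in $\ell_\tau\cap\Bu$ are critical points of $u$. The same holds for $v$.
\end{itemize}
Property (i) follows from Lemma \ref{yaxis} and the assumption on $\Gamma$. In case (b), property (ii) is Proposition \ref{cone}. In case (a) it follows from Lemma \ref{dich}. Indeed, if $u$ or $v$ were constant on $\ell_\tau$, then so would be $z$, and $\Gamma$ would contain the whole circle.

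By (i), each component of $G\cap\ell_\tau$ is an arc at whose endpoints $u=v$. So $u$ and $v$ have the same range on it, and this range is not a point.

\step{Step 1.} We construct a calibration. Let $m(\tau)<M(\tau)$ be the values of $u$ at the ends of $\ell_\tau$. They are $C^1$ functions of $\tau\in I$. Put
\[
\Sigma:=\{(\tau,t):\ \tau\in I,\ m(\tau)\le t\le M(\tau)\}.
\]
For $(\tau,t)\in\Sigma$, let $g(\tau,t)=(g_1,g_2)$ be the value of $Du$ at a point of $\ell_\tau$ where $u=t$. If there are several such points, they are all critical by (ii). So $g$ is well defined and, by compactness, continuous in $\Sigma$. Set
\[
b=(b_1,b_2):=|g|^{p-2}g,\qquad e(\tau,t):=\tfrac1{p'}|g|^p+F(t).
\]
Let $\phi\in C^1_c(\operatorname{int}\Sigma)$. We test \eqref{noether}, for $K=\partial_\vt$, with the function $\phi(\tau,u)\in C^1_c(\Bu)$. This gives
\[
\iint\big(b_1\phi_\tau+e\,\phi_t\big)(\tau,u)\,(-u_\vt)\,\rho\,d\tau\,d\vt=0.
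\]
The substitution $t=u$ turns this into $\iint_\Sigma\rho(b_1\phi_\tau+e\,\phi_t)\,d\tau\,dt=0$. Thus the continuous field $\rho(b_1,e)$ is divergence free in the simply connected $C^1$ region $\Sigma$. Hence there is $S\in C^1(\Sigma)$ with
\[
S_t=\rho\,b_1,\qquad S_\tau=-\rho\,e.
\]
Let also $T(\tau,t):=\int_{m(\tau)}^tb_2(\tau,s)\,ds$. For $w\in\{u,v\}$ we have $(\tau,w)\in\Sigma$ in $G$, and
\begin{equation}\label{null}
\rho\,\cL(w)=\partial_\tau[S(\tau,w)]+\partial_\vt[T(\tau,w)]+\rho\,Y(w),
\end{equation}
where
\[
Y(w):=\tfrac1p|Dw|^p-b(\tau,w)\cdot Dw+\tfrac1{p'}|g(\tau,w)|^p.
\]
By Young's inequality, $Y(w)\ge0$, with equality exactly where $Dw=g(\tau,w)$. In particular, $Y(u)=0$.

\step{Step 2.} We show that $Dv=g(\tau,v)$ in $G$. Let $[\alpha,\beta]\subset I$ and $G':=G\cap\{\alpha<\tau<\beta\}$. We subtract the two identities \eqref{null} and integrate over $G'$.

The terms with $T$ cancel on each component of $G\cap\ell_\tau$. By (i), the function $S(\tau,v)-S(\tau,u)$, extended by zero outside $G$, is Lipschitz for $\alpha\le\tau\le\beta$. Moreover $\int_{G'}\cL(v)=\int_{G'}\cL(u)$, because $G'$ is symmetric in $x$ and $F$ is even. Therefore
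\[
\int_{G'}Y(v)=\Phi(\alpha)-\Phi(\beta),\qquad
\Phi(\tau):=\int_{G\cap\ell_\tau}\big(S(\tau,v)-S(\tau,u)\big)\,d\vt.
\]
From the formula for $S_t$,
\[
|\Phi(\tau)|\le\rho\,\max_{\ell_\tau}\big(|\nabla u|^{p-2}|u_\tau|\big)\int_{G\cap\ell_\tau}z\,d\vt.
\]
The right-hand side tends to zero at each endpoint $\tau_0$ of $I$:
\begin{itemize}
\item If $0<\tau_0<1$, then $z\to0$ uniformly on $G\cap\ell_\tau$, by (i).
\item If $\tau_0=0$, then $\rho\to0$ in case (a), and $u_y\to0$ in case (b).
\item If $\tau_0=1$, then in case (a) we have $u_r\to0$ under (N) and $z\to0$ under (D). In case (b) the chords shrink to a point.
\end{itemize}
Hence $Y(v)=0$ in $G$, as claimed.

\step{Step 3.} We reach a contradiction. By (ii), (F3), and Fubini's theorem, there is $\tau\in I$ such that, along $\ell_\tau$, $u_\vt<0$ a.e. in $\{u\ne0\}$ and $v_\vt<0$ a.e. in $\{v\ne0\}$. Let $(\vt_1,\vt_2)$ be a component of $G\cap\ell_\tau$, and let $t_i:=u(\vt_i)=v(\vt_i)$. On this arc both $u$ and $v$ solve $w_\vt=-\gamma(w)$, where $\gamma(t):=-\rho\,g_2(\tau,t)$. The zeros of $\gamma$ are the critical values of $u|_{\ell_\tau}$, so $\gamma>0$ a.e.

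If $v(\vt)>0$ at some point of the arc, then $u,v>0$ in $[\vt_1,\vt]$, and a change of variables gives
\[
\int_{u(\vt)}^{t_1}\frac{dt}{\gamma(t)}=\vt-\vt_1=\int_{v(\vt)}^{t_1}\frac{dt}{\gamma(t)}.
\]
This contradicts $u(\vt)>v(\vt)$. So $v\le0$ on the arc. Starting from $\vt_2$, we find in the same way that $u\ge0$ on the arc. Then $t_1\le0\le t_2$, whereas $t_1>t_2$.
\end{proof}

We say that a nodal domain \emph{reaches the boundary} at $P\in\partial B$ if it contains $sP$ for all $s<1$ close to $1$.

\begin{coro}\label{one}
At most one nodal domain reaches the boundary.
\end{coro}
\begin{proof}
By Lemma \ref{yaxis} and Proposition \ref{calib}(a), each nodal domain is invariant under the reflections in both axes, and hence under $P\mapsto-P$. If it reaches the boundary at $P$, then it contains a path in $B$ with endpoints $P$ and $-P$. Suppose that a second nodal domain reaches the boundary at $P'$. Then $P'\ne\pm P$, so the pairs $\pm P$ and $\pm P'$ separate each other on $\partial B$. The two paths must cross, which is impossible.
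\end{proof}

\subsection{The rigidity theorem}

\begin{proof}[Proof of Theorem \ref{thmS}]
Assume that $u$ is not radial. We have to show that $z\equiv0$.

\step{Case I: the Neumann condition.} By Proposition \ref{calib}(b) and Corollary \ref{one}, there is at most one nodal domain. Suppose that there is one, say with $z>0$ in it. Then $f(u)\ge f(v)$ in $B$. By Lemma \ref{yaxis}, $u=-v>0$ at some point of the $y$-axis, so the inequality is strict in an open set. This is impossible, because (N) implies $\int_Bf(u)=\int_Bf(v)=0$.

\step{Case II: the Dirichlet condition.} Let $\beta(\theta):=-u_r(1,\theta)$, which is nonincreasing on $[0,\pi]$. Let $\tilde\beta(\theta):=-v_r(1,\theta)=-\beta(\pi-\theta)$. By Corollary \ref{one}, the function $\beta-\tilde\beta=-z_r(1,\cdot)$ does not change sign. The field in \eqref{noether} is continuous in $\overline B$, so its flux through $\partial B$ vanishes. For $K=(1,0)$ this is the Rellich identity
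\[
0=\int_0^\pi|\beta|^p\cos\theta\,d\theta=\int_0^{\pi/2}\big(|\beta|^p-|\tilde\beta|^p\big)\cos\theta\,d\theta.
\]
The factor $|\beta|^p-|\tilde\beta|^p$ has the sign of $(\beta-\tilde\beta)(\beta+\tilde\beta)$, and $\beta+\tilde\beta\ge0$ on $[0,\frac\pi2]$. Hence this product vanishes identically.

At a point $\theta\in[0,\frac\pi2]$ where $\beta\ne\tilde\beta$, we thus have $\beta(\theta)=\beta(\pi-\theta)$, and both values equal $\beta(\frac\pi2)$ by monotonicity. So the continuous function $\beta-\tilde\beta$ takes only the values $0$ and $2\beta(\frac\pi2)$. It follows that either $\beta\equiv\tilde\beta$ or $\beta$ is constant.

Suppose that $\beta$ is constant. Applying Lemma \ref{cauchy} to $u$ and its rotations, we get $\xi=0$ in the components of $\cR$ that meet $\partial B$. By Proposition \ref{inner}, $\xi=0$ in the other components as well. So $u$ is radial, which we have excluded.

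Therefore $\beta\equiv\tilde\beta$. By Lemma \ref{cauchy}, $z=0$ in every component of $\cR$ that meets $\partial B$. The other components are centered annuli, by Proposition \ref{inner}. Let $r_0$ be the supremum of their outer radii, with $r_0:=0$ if there are none. In $\{r_0<r<1\}$ we have $\nabla z=0$. Indeed, $z$ vanishes near the points where $\nabla u\ne0$ and, being even in $x$, also near the points where $\nabla v\ne0$. Consequently, $z=0$ in $\{r_0\le r\le1\}$.

It remains to see that $r_0=0$. If $r_0>0$, the circle $\{r=r_0\}$ consists of critical points. So no component of $\cR$ inside it meets $\partial B$, and $u$ is radial and nontrivial in $\{r<r_0\}$. But $2u(r_0)=z(r_0)=0$, in contradiction with Lemma \ref{ode}.
\end{proof}

\begin{remark}
In dimension $N\ge3$, the argument of Proposition \ref{calib}(a) does not exclude a nodal domain shaped like a ring around the axis of symmetry. This is why the proof is confined to the plane.
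\end{remark}

\section{Minimizers and second eigenfunctions}\label{sec:min}

\subsection{Rearrangements}

The circular symmetrization $u^*$ is the foliated Schwarz symmetric function which is equimeasurable with $u$ on each circle $\{r=\text{const}\}$. Let $H$ be a half-plane with $0\in\partial H$, and let $\sigma$ be the reflection in $\partial H$. The polarization $u^H$ equals $\max\{u,u\circ\sigma\}$ in $H$ and $\min\{u,u\circ\sigma\}$ outside $H$. Both operations preserve $W^{1,p}(B)$, $W^{1,p}_0(B)$, and the distribution of $u$. Moreover, see \cite{SW,VS},
\begin{equation}\label{ps}
\int_B|\nabla w^\pm|^p\le\int_B|\nabla u^\pm|^p\qquad\text{for }w\in\{u^*,u^H\}.
\end{equation}
The following lemma recovers $u$ from $u^*$.

\begin{lemma}\label{recover}
Let $U\not\equiv0$ be a foliated Schwarz symmetric solution which is odd in $x$. Let $u\in C^1(\overline B)$ satisfy $u^*=k_1U^+-k_2U^-$ with $k_1,k_2>0$, and $\int_B|\nabla u|^p=\int_B|\nabla u^*|^p$. Assume that each $u^H$ is differentiable wherever it does not vanish. Then $u$ is a rotation of $u^*$.
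\end{lemma}
\begin{proof}
By (F2), $U>0$ in $B_+$. So $U$ is nonconstant on every circle $\{r=\text{const}\}$ in $B$. By Lemma \ref{dich} and (F3), $u^*_\theta\ne0$ a.e. in $B$. Fix $r$ such that $u^*_\theta(r,\cdot)\ne0$ a.e.

Let $P\ne P'$ be points of this circle with $u(P)=u(P')\ne0$, and choose $H\ni P$ with $\sigma P=P'$. Both $u$ and $u\circ\sigma$ touch $u^H$ from below at $P$, so they have the same gradient there. Thus
\begin{equation}\label{match}
u_\theta(P)=-u_\theta(P').
\end{equation}
It follows that a regular value $t\ne0$ of $u(r,\cdot)$ cannot be attained three times. Hence, for a.e. $t$ in the range of $u(r,\cdot)$, the set $\{u(r,\cdot)>t\}$ is an arc $(\theta_-(t),\theta_+(t))$.

These arcs are nested. Their length is an absolutely continuous function of $t$, because $u^*_\theta(r,\cdot)\ne0$ a.e. So $\theta_+$ and $\theta_-$ are absolutely continuous, and \eqref{match} gives $(\theta_++\theta_-)'=0$ a.e. We conclude that
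\[
u(r,\theta)=u^*(r,\theta-\alpha(r))
\]
for a.e. $r$, and by continuity for all $r\in(0,1)$.

Now $\int u\,e^{i\theta}d\theta=e^{i\alpha}\int u^*\cos\theta\,d\theta$, and the last integral is positive. So $\alpha$ can be chosen of class $C^1$, and
\[
\int_B|\nabla u|^p=\int_B\big((u^*_r-\alpha'u^*_\theta)^2+r^{-2}(u_\theta^*)^2\big)^{p/2}.
\]
Since $u_r^*$ is even and $u_\theta^*$ is odd in $\theta$, strict convexity shows that this exceeds $\int_B|\nabla u^*|^p$ unless $\alpha'\equiv0$.
\end{proof}

\subsection{The Neumann problem}

\begin{proof}[Proof of Theorem \ref{thmN}]
The infimum \eqref{lpq} is positive and attained, by the direct method. For every $w\in W^{1,p}(B)$,
\begin{equation}\label{poinc}
\int_B|\nabla w|^p\ge\lambda_{p,q}\min_{c\in\R}\|w-c\|_q^p.
\end{equation}

\step{Step 1.} Every minimizer $u$ solves \eqref{eq}, (N) with $\lambda=\lambda_{p,q}$. This is \cite[Theorem 1.1]{MSS} when $p<2$, and we give a short argument for all $p$. Let $s:=f_q(u)$ if $q>1$. If $q=1$, let $s:=\sign(u)$ in $\{u\ne0\}$, and let $s$ be a constant in $[-1,1]$ on $\{u=0\}$, chosen so that $\int_Bs=0$.

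By \eqref{poinc} and H\"older's inequality, $\int_B|\nabla w|^p\ge\lambda_{p,q}|\int_Bsw|^p$, with equality for $w=u$. Taking the first variation gives $-\Delta_pu=\lambda_{p,q}s$ and (N). By (F3), $s=0$ a.e. in $\{u=0\}$, so $s=f_q(u)$.

\step{Step 2.} No minimizer is radial. Suppose that $u$ is a radial minimizer. By Lemma \ref{ode}, $c:=u(1)\ne0$, and we may assume that $c>0$. Since $(r|u'|^{p-2}u')'=-rf(u)$ and $u'(1)=0$, we have $u'>0$ and $c/2<u<c$ for $r<1$ close to $1$.

Extend $u$ by $c$ outside $B$, and put $u_\eps(x,y):=u(x-\eps,y)$ and $C_\eps:=B\setminus(B-(\eps,0))$. For small $\eps>0$ and all $k\in\R$,
\[
\int_B|\nabla u_\eps|^p=\int_{B\setminus C_\eps}|\nabla u|^p<\lambda_{p,q},\qquad
\int_B|u_\eps-k|^q=\int_B|u-k|^q+\int_{C_\eps}\big(|c-k|^q-|u-k|^q\big).
\]
Let $k_\eps$ minimize $k\mapsto\|u_\eps-k\|_q$. The only minimizer of $k\mapsto\|u-k\|_q$ is $0$; for $q=1$ this uses the continuity of $u$. Hence $k_\eps\to0$, and $k_\eps<u<c$ in $C_\eps$ for small $\eps$. Therefore $\|u_\eps-k_\eps\|_q\ge\|u-k_\eps\|_q\ge1$, which contradicts \eqref{poinc}.

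\step{Step 3.} Conclusion. Let $u$ be a minimizer. By \eqref{ps}, $U:=u^*$ and all the polarizations $u^H$ are minimizers, and hence $C^1$ solutions. By Step 2 and Theorem \ref{thmS}, $U$ is odd in $x$. It is positive in $B_+$ by (F2), and nondecreasing in $x$ by Proposition \ref{cone}. Lemma \ref{recover} shows that $u$ is a rotation of $U$.

Lemma \ref{picone}, with $G=\overline B\cap\{x>0\}$, and the normalization $\|U\|_q=1$ show that $U$ does not depend on $u$. Finally, every normalized odd function is admissible in \eqref{lpq}, which gives the formula for $\lambda_{p,q}$.
\end{proof}

\subsection{The Dirichlet problem}

Let $q=p$, $\lambda_2:=\lambda_2(p;B)$, and $R(w):=\int_B|\nabla w|^p/\int_B|w|^p$. The next lemma is standard.

\begin{lemma}\label{loop}
Let $w\in W^{1,p}_0(B)$ satisfy $w^\pm\not\equiv0$ and $R(w^\pm)\le\lambda_2$. Then $aw^+-bw^-$ is a second eigenfunction for some $a,b>0$.
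\end{lemma}
\begin{proof}
The unit sphere of $\operatorname{span}\{w^+,w^-\}$ is compact and symmetric, has genus two, and $R\le\lambda_2$ on it. If it contained no critical point of $R$ at level $\lambda_2$, an odd pseudo-gradient flow would deform it into $\{R<\lambda_2\}$. This is incompatible with the minimax definition of $\lambda_2$. So it contains a second eigenfunction, which must change sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $u$ be a second eigenfunction. It changes sign, and testing with $u^\pm$ gives $R(u^\pm)=\lambda_2$. By \eqref{ps} and Lemma \ref{loop}, $U:=a(u^*)^+-b(u^*)^-$ is a second eigenfunction for some $a,b>0$, and it is foliated Schwarz symmetric. By the main theorem of \cite{ADS}, second eigenfunctions in a ball are not radial, for any $p>1$. So $U$ is odd in $x$, by Theorem \ref{thmS}.

Then $U$ is a positive Dirichlet eigenfunction in $B_+$. It is therefore the first eigenfunction of $B_+$, which is unique up to a factor, and $\lambda_2=\lambda_1(p;B_+)$.

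We have $u^*=a^{-1}U^+-b^{-1}U^-$, so
\[
\int_B|\nabla u^*|^p=\lambda_2\int_B|u|^p=\int_B|\nabla u|^p.
\]
Lemma \ref{loop} applies to each $u^H$ as well, and shows that $u^H$ is of class $C^1$ outside its zero set. By Lemma \ref{recover}, $u$ is a rotation of $u^*$. In particular $u^*\in C^1$. Since $U_x(0,0)\ne0$ by (F2), we conclude that $a=b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{ABP}, $\lambda_3(p;B)\le\lambda_1(p;B_+)$, so Theorem \ref{thmD} gives $\lambda_3=\lambda_2$. If also $\lambda_4=\lambda_2$, then the set of normalized second eigenfunctions has genus at least three \cite{Sz}. By Theorem \ref{thmD}, this set consists of the rotations of one odd function, so its genus is two.

Finally, as $p\to1$, we have $\lambda_2(p;B)\to h_2(B)$ by \cite{Pa} and $\lambda_1(p;B_+)\to h_1(B_+)$ by \cite{KF}.
\end{proof}

\end{document}
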